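\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}

\title[A dimension-free Haj\'os theorem]{A dimension-free Haj\'os theorem and exponential improvements to the theorems of Minkowski and Dirichlet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Minkowski proved that every unimodular lattice in $\R^d$ has a nonzero vector of supremum norm at most $1$. Haj\'os proved that a lattice with no shorter vector is triangular, up to a permutation of the coordinates. We show that this rigidity is stable uniformly in the dimension. If a unimodular lattice has no nonzero vector of supremum norm less than $e^{-r}$, and $\eta=C(r+1/d)^{1/20}$ with $C$ absolute, then after a permutation of the coordinates it contains at least $(1-\eta^2)d$ independent vectors which form a triangular matrix up to a Euclidean error $\eta\sqrt d$ in each column. The theorem thus applies to lattice packings of cubes whose density is exponentially small. We deduce that Minkowski's linear forms theorem can be improved by a factor exponential in $d$ for every lattice with Euclidean minimum of order $\sqrt d$, and that Dirichlet's theorem admits a corresponding improvement. The proof is analytic, and does not use Haj\'os's theorem or factorizations of abelian groups.
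\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Write $\|\cdot\|$ for the supremum norm and $|\cdot|$ for the Euclidean norm. Let $X_d=\SL_d(\R)/\SL_d(\Z)$ be the space of unimodular lattices in $\R^d$, with its invariant probability measure $\mu_d$, and put
\[
\Delta(\Lambda):=\max_{v\in\Lambda\smallsetminus\{0\}}\log\frac1{\|v\|}\qquad(\Lambda\in X_d).
\]
Minkowski's linear forms theorem, which contains Dirichlet's approximation theorem, says that $\Delta\ge0$. The description of the equality case was conjectured by Minkowski and established in \cite{H}.

\begin{thm}[Haj\'os]\label{thm:hajos}
A lattice $\Lambda\in X_d$ satisfies $\Delta(\Lambda)=0$ if and only if, after a permutation of the coordinates, it is generated by the columns of an upper triangular unipotent matrix.
\end{thm}

In particular, after reducing the entries above the diagonal, such a lattice has a basis $v_1,\dots,v_d$ with
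\begin{equation}\label{eq:flag}
v_j\in\cQ_j:=[-1,1]^j\times\{0\}^{d-j}\qquad(1\le j\le d).
\end{equation}

To decide when Dirichlet's theorem can be improved, one has to understand the lattices for which $\Delta$ is merely small. Following \cite{KW}, call a real $m\times n$ matrix $A$ \emph{$\psi$-Dirichlet} if for every large $t$ the inequalities
\[
\|Aq-p\|^m<\psi(t),\qquad \|q\|^n<t
\]
have a solution with $p\in\Z^m$ and $0\ne q\in\Z^n$. This property is governed by the visits of a diagonal orbit to the sets $\Delta^{-1}[0,r]\subset X_{m+n}$. Kleinbock, Str\"ombergsson and Yu \cite{KSY} proved that
\begin{equation}\label{eq:KSY}
\mu_d\bigl(\Delta^{-1}[0,r]\bigr)\asymp_d r^{(d-1)(d+2)/2}\log^{d(d-1)/2}(1/r)\qquad(r\to0^+),
\end{equation}
and derived a partial zero-one law for $\psi$-Dirichlet matrices, which Str\"ombergsson and Yu \cite{SY} have since completed. The authors of \cite{KSY} point out that Haj\'os's algebraic proof does not seem to extend to $r>0$. They start instead from Theorem \ref{thm:hajos} and a compactness argument, and so their description of $\Delta^{-1}[0,r]$ holds below an unspecified threshold depending on $d$. Recently Frijio \cite{F} determined how fast a unimodular lattice must approach $\Delta^{-1}\{0\}$ when the total overlap of the unit cubes centered at its points tends to zero.

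These results concern arrangements of cubes which are almost tilings. For fixed $r$ and large $d$ the situation is quite different. A lattice with $\Delta(\Lambda)=r$ gives a packing of cubes of density $e^{-rd}$, which leaves almost all of space uncovered. For instance, $\Delta^{-1}[0,r]$ contains a rescaled copy of every sublattice of index at most $e^{rd}$ of every lattice in Theorem \ref{thm:hajos}. By comparison, a $\mu_d$-random lattice gives density $2^{-d+o(d)}$. The question we address is whether a triangular structure is still forced when $r$ is a small constant \emph{independent of the dimension}.

\subsection{Main results}
Our main theorem says that it is: the conclusion \eqref{eq:flag} survives, up to an error which is small compared with the diameter of the unit cube. Here and below $\dist$ denotes Euclidean distance.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $d\ge2$ and $0<\eta<1$, and let $\Lambda\in X_d$ satisfy
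\begin{equation}\label{eq:hyp}
\Delta(\Lambda)\le c\eta^{20}-\frac1d.
\end{equation}
Then, after a permutation of the coordinates, $\Lambda$ contains linearly independent vectors $v_1,\dots,v_N$ with $N\ge(1-\eta^2)d$ and
\[
\dist(v_j,\cQ_j)<\eta\sqrt d\qquad(1\le j\le N).
\]
\end{thm}

The constant $c$ is effective. It keeps the same meaning in the statements below.

\begin{remark}\label{rmk:sharp}
The shape of the theorem is optimal in three respects.

(1) The right side of \eqref{eq:hyp} cannot be replaced by a constant greater than $\log2$. By Siegel's mean value theorem, most lattices have $\Delta\le\log2+o(1)$ and Euclidean minimum at least $(1-o(1))\sqrt{d/2\pi e}$.

(2) One cannot take $N=d$, as a rescaling of $\Z^{d-1}\times e^{rd}\Z$ shows.

(3) For fixed $\varepsilon>0$ and small $\eta$, one cannot replace $\cQ_j$ by a coordinate cube of dimension $j-2\varepsilon d$. Indeed, choose the entries above the diagonal in Theorem \ref{thm:hajos} independently and uniformly in $[0,1]$. The lattice points whose last nonzero coordinate has a given index $l$ and a given value form a uniformly distributed coset of a unimodular lattice in $\R^{l-1}$. So the expected number of lattice points which lie within $\eta\sqrt d$ of a coordinate cube of dimension at most $l-\varepsilon d$ is at most $C^d\eta^{\varepsilon d-1}$, with $C$ absolute. This tends to zero if $\eta$ is small in terms of $\varepsilon$.

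On the other hand, we do not expect the exponent $20$ to be optimal, and we do not claim that the $v_j$ extend to a basis. The theorem is a statement about large $d$, and does not recover Theorem \ref{thm:hajos}.
\end{remark}

The first vector $v_1$ alone gives an improvement of Minkowski's theorem.

\begin{cor}\label{cor:mink}
Let $0<\eta<1$, and suppose that every nonzero vector of $\Lambda\in X_d$ has Euclidean length at least $\eta\sqrt d$. Then $\Lambda$ contains a nonzero vector $v$ with
\[
\|v\|^d<\exp(1-c\eta^{20}d).
\]
\end{cor}

Davenport and Schmidt \cite{DS} showed that Dirichlet's theorem can be improved by some constant factor for badly approximable vectors. The next corollary is a quantitative form of this, in which the gain is exponential in the dimension.

\begin{cor}\label{cor:dir}
Let $A$ be a real $m\times n$ matrix, let $d=m+n$, and let $0<\eta<1$. Suppose that
\[
\Bigl(\frac{|Aq-p|}{\sqrt m}\Bigr)^m\Bigl(\frac{|q|}{\sqrt n}\Bigr)^n\ge\eta^d
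\]
for all $p\in\Z^m$ and all but finitely many $q\in\Z^n$. Then $A$ is $\psi$-Dirichlet for $\psi(t)=\exp(1-c\eta^{20}d)/t$.
\end{cor}

For lattices coming from number fields, the improvement holds for boxes of every shape.

\begin{cor}\label{cor:field}
Let $\mathfrak a$ be a nonzero fractional ideal of a totally real field of degree $d\ge2$ and discriminant $\rho^d$, with embeddings $\iota_1,\dots,\iota_d$. If $b_1,\dots,b_d>0$ satisfy
\[
b_1\cdots b_d\ge\exp(1-c\rho^{-10}d)\,\rho^{d/2}\operatorname{N}(\mathfrak a),
\]
then some nonzero $x\in\mathfrak a$ has $|\iota_i(x)|<b_i$ for all $i$.
\end{cor}

Minkowski's theorem requires $b_1\cdots b_d>\rho^{d/2}\operatorname{N}(\mathfrak a)$. So the gain is exponential along any sequence of fields with bounded root discriminant, such as an unramified tower.

Finally we obtain a complement to \eqref{eq:KSY} which is uniform in the dimension.

\begin{cor}\label{cor:measure}
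There is an absolute constant $C$ such that for all $d\ge2$ and $r\ge0$,
\[
\mu_d\bigl(\Delta^{-1}[0,r]\bigr)\le\bigl(C(r+1/d)\bigr)^{d^2/80}.
\]
\end{cor}

\subsection{Discussion of the proof of Theorem \ref*{thm:main}}
Rescale $\Lambda$ so that it packs unit cubes, and let $V$ be its covolume. With $T(x)=\max\{1-|x|,0\}$, the packing property says that
\[
\sum_{v\in\Lambda}\prod_iT(v_i)=1.
\]
Poisson summation turns the left side into the total mass of a probability measure on the dual lattice, which has an atom of mass $1/V$ at the origin. This is Siegel's proof \cite{S1} that $V\ge1$.

Suppose that $\Lambda$ has no short Euclidean vector. We perturb $T$ to $T+\lambda H$, where $H$ is positive definite and has integral zero, and we show that the perturbed sum is exponentially close to its term $v=0$. Since this holds on an interval of values of $\lambda$, polynomial approximation shows that almost all of the probability measure is needed to account for that one term. Only an exponentially small mass is left for the atom, so $V$ is exponentially large.

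The difficulty is that $H$ is not supported in $(-1,1)$, and the perturbed sum has exponentially many terms of both signs. We place $T+\lambda H$ at the center of a complex disc of functions. The sum is bounded on the whole disc by positive definiteness, and the terms $v\ne0$ are small near one boundary point. Subharmonicity carries this saving to the center (Section \ref{sec:outside}).

To find the later vectors, we let the points of $\Lambda$ in $W=\operatorname{span}(v_1,\dots,v_{j-1})$ take the place of the origin, and we perturb only those coordinates $i$ for which $e_i$ is far from $W$. A Gaussian comparison shows that in these coordinates $\Lambda\cap W$ behaves almost like a single point (Section \ref{sec:inside}). The sets of unperturbed coordinates increase with $j$, and this produces the permutation.

\begin{remark}
Positive definite functions are the basis of the packing bounds of Delsarte \cite{D} and Cohn and Elkies \cite{CE}, and Fourier analysis was applied to lattice cube tilings by Kolountzakis \cite{Ko}. The volume argument in Lemma \ref{lem:convex} is in the spirit of Hansel's lemma \cite{Ha}, and its application to a quadratic form follows the usual proofs of the Hanson--Wright inequality \cite{HW}. The polynomial in Section \ref{sec:key} is the familiar majority, or amplification, polynomial.
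\end{remark}

\subsection*{Notation and conventions}
The standard basis of $\R^d$ is $e_1,\dots,e_d$, and $g$ always denotes a standard Gaussian vector in $\R^d$. We put $\widehat f(\xi)=\int f(x)e^{-2\pi i x\xi}\,dx$. For continuous, compactly supported functions $f,f':\R\to\R$, we write $f\succeq f'$ if $\widehat{f-f'}\ge0$ everywhere. A subset of $\R^d$ is \emph{separated} if $\|x-y\|\ge1$ for any two distinct points $x,y$ of it. In Sections \ref{sec:prelim}--\ref{sec:key}, $v_i$ denotes the $i$-th coordinate of a vector $v$.

\section{Some preliminaries for Theorem \ref*{thm:main}}\label{sec:prelim}

Theorem \ref{thm:main} will follow by repeated use of the next proposition.

\begin{prop}\label{prop:key}
There is an absolute constant $c_1>0$ with the following property. Let $0<\sigma\le1$, and let $\Lambda\subset\R^d$ be a separated lattice of covolume $V$. Let $W\subset\R^d$ be a linear subspace, and let $I\subset\{1,\dots,d\}$ be a set of at least $\sigma d$ indices such that $\dist(e_i,W)^2\ge\sigma$ for all $i\in I$. Assume that
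\begin{equation}\label{eq:long}
\sum_{i\in I}v_i^2\ge\sigma d\quad\text{for every $v\in\Lambda\smallsetminus W$ with $|v_i|<1$ for all $i\notin I$.}
\end{equation}
Then $\log V\ge c_1\sigma^{10}d-5$.
\end{prop}

We keep the hypotheses of the proposition until the end of Section \ref{sec:key}. Put $k=\#I$ and $L=\Lambda\cap W$, and fix the parameters
\begin{equation}\label{eq:param}
\alpha=\frac{\sigma^2}{26},\qquad\beta=\frac{\alpha}{800},\qquad R=\Bigl\lceil\frac{14}{\beta\sqrt\sigma}\Bigr\rceil,\qquad\lambda_0=\frac{\beta^3\sigma^2}{225}.
\end{equation}
Since $R\le15/(\beta\sqrt\sigma)$, we have
\begin{equation}\label{eq:lamR}
\lambda_0R^2\le\beta.
\end{equation}

\subsection{Lattice sums}
Recall that $T(x)=\max\{1-|x|,0\}$, so that $\widehat T(\xi)=\sin^2(\pi\xi)/(\pi\xi)^2$. For $\Gamma\in\{\Lambda,L\}$ and a compactly supported function $f:\R\to\mathbb C$, define
\[
F_\Gamma(f):=\sum_{v\in\Gamma}\ \prod_{i\in I}f(v_i)\prod_{i\notin I}T(v_i),\qquad \cD(f):=F_\Lambda(f)-F_L(f).
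\]
Thus $\cD(f)$ is the same sum taken over $\Lambda\smallsetminus W$.

\begin{lem}\label{lem:pos}
Let $\Gamma\in\{\Lambda,L\}$.
\begin{enumerate}
\item If $f$ vanishes outside $(-1,1)$, then $F_\Gamma(f)=f(0)^k$.
\item If $f_0,f_1\succeq0$, then the polynomial $s\mapsto F_\Gamma(f_0+sf_1)$ has nonnegative coefficients. In particular $|F_\Gamma(f_0+sf_1)|\le F_\Gamma(f_0+f_1)$ for all complex $s$ with $|s|\le1$.
\item If $f\succeq0$, then $F_\Lambda(f)\ge V^{-1}\widehat f(0)^k$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $\Gamma\cap(-1,1)^d=\{0\}$. In (2), each coefficient is a sum of expressions $\sum_{v\in\Gamma}\prod_ih_i(v_i)$ with $h_i\in\{f_0,f_1,T\}$. The summand is a finitely supported positive definite function on the discrete abelian group $\Gamma$. Its Fourier transform is therefore nonnegative, and the value at the trivial character is the sum in question. For (3), apply Poisson summation and keep only the zero frequency. This is legitimate because the periodized function is continuous and has nonnegative Fourier coefficients, so its Fourier series converges absolutely.
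\end{proof}

\subsection{The test functions}
Let $\varphi$ be the law of the difference of two independent uniform elements of $\{1,\dots,R\}$. It is a symmetric probability measure on the integers of absolute value less than $R$, and
\begin{equation}\label{eq:fejer}
0\le\widehat\varphi\le1,\qquad\int_0^1\widehat\varphi=\frac1R,\qquad|\widehat\varphi'|\le2\pi R,\qquad\sum_a a^2\varphi(a)=\frac{R^2-1}6.
\end{equation}
Define
\[
B(x):=T(2x),\qquad S:=B*\varphi,\qquad H:=B-S.
\]
Then $B,S,H\succeq0$ and $\widehat H(0)=0$. Since $1-2|x|\le(1-|x|)^2$, we also have the pointwise bounds
\begin{equation}\label{eq:pointwise}
(1-2|x|)T(x)\le B(x)\le(1-x^2)T(x),\qquad 0\le S\le T*\varphi.
\end{equation}

\begin{lem}\label{lem:dom}
We have $R^2T\succeq H$.
\end{lem}

\begin{proof}
We have $\widehat B(\xi)=2\sin^2(\pi\xi/2)/(\pi\xi)^2\le2/(\pi\xi)^2$. Also, by \eqref{eq:fejer},
\[
1-\widehat\varphi(\xi)=2\sum_a\varphi(a)\sin^2(\pi a\xi)\le2\sin^2(\pi\xi)\sum_aa^2\varphi(a)\le\frac{R^2}3\sin^2(\pi\xi).
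\]
Hence $\widehat H=\widehat B\,(1-\widehat\varphi)\le R^2\,\widehat T$.
\end{proof}

\subsection{A Gaussian comparison}
For $w\in\R^d$ put $\omega(w):=\prod_{i=1}^dT(w_i)$.

\begin{lem}\label{lem:convex}
Let $\mathcal X\subset\R^d$ be separated, and let $\Phi:\R^d\to[0,\infty)$ be continuous and convex in each variable separately. Then
\[
\sum_{w\in\mathcal X}\omega(w)\Phi(w)\le\E\,\Phi(g).
\]
\end{lem}

\begin{proof}
Let $Q=(-\frac12,\frac12)^d$. The sets $Q\cap(Q+w)$, $w\in\mathcal X$, are pairwise disjoint. When it is nonempty, $Q\cap(Q+w)$ is a box with volume $\omega(w)$ and center $w/2$. Jensen's inequality, applied one coordinate at a time, gives
\[
\sum_{w\in\mathcal X}\omega(w)\Phi(w)\le\sum_{w\in\mathcal X}\int_{Q\cap(Q+w)}\Phi(2u)\,du\le\E\,\Phi(U),
\]
where $U$ is uniform on $[-1,1]^d$. The variables $U_i$ and $g_i$ are symmetric, and $\Prob(|g_i|>x)\ge\Prob(|U_i|>x)$ for all $x\ge0$, because the density of $|g_i|$ is less than $1$. The even part of a convex function on $\R$ is nondecreasing on $[0,\infty)$. So we may replace the $U_i$ by the $g_i$, one at a time, without decreasing the expectation.
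\end{proof}

\section{The lattice points outside the subspace}\label{sec:outside}

By Lemma \ref{lem:pos}, both $F_\Lambda(T+\lambda H)$ and $F_L(T+\lambda H)$ lie between $0$ and $e^{\lambda k}$ when $\lambda\ge0$. We now gain an exponential factor for their difference. This is the only place where \eqref{eq:long} is used.

\begin{lem}\label{lem:outside}
For $0\le\lambda\le\lambda_0$ we have $|\cD(T+\lambda H)|\le2e^{\lambda k-\alpha\lambda d}$.
\end{lem}

\begin{proof}
For $\zeta\in\mathbb C$ put
\[
f_\zeta:=T+\lambda H+\zeta\lambda S=T+\lambda B+(\zeta-1)\lambda S,
\]
and let $\chi(\zeta):=\cD(f_\zeta)$. This is a polynomial in $\zeta$, and we have to bound $\chi(0)$. For $|\zeta|\le1$ and $\Gamma\in\{\Lambda,L\}$, parts (2) and (1) of Lemma \ref{lem:pos} give $|F_\Gamma(f_\zeta)|\le F_\Gamma(T+\lambda B)=(1+\lambda)^k$. Hence
\begin{equation}\label{eq:disc}
|\chi(\zeta)|\le2e^{\lambda k}\qquad(|\zeta|\le1).
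\end{equation}

Near $\zeta=1$ we can do better. By \eqref{eq:pointwise} we have $T+\lambda B\le e^{\lambda(1-x^2)}T$. The function $T*\varphi$ vanishes for $|x|\ge R$, and $e^{\lambda(1-x^2)}\ge\frac12$ for $|x|<R$ by \eqref{eq:lamR}. Therefore
\[
|f_\zeta(x)|\le e^{\lambda(1-x^2)}\bigl(T+b\,T*\varphi\bigr)(x),\qquad\text{where }b:=2\lambda|\zeta-1|.
\]
A vector $v$ which contributes to $\cD(f_\zeta)$ lies outside $W$ and has $|v_i|<1$ for $i\notin I$. So \eqref{eq:long} applies to it, and
\[
|\chi(\zeta)|\le e^{\lambda k-\sigma\lambda d}\,F_\Lambda(T+b\,T*\varphi).
\]
Since $T\succeq T*\varphi\succeq0$, Lemma \ref{lem:pos} bounds the last factor by $F_\Lambda((1+b)T)=(1+b)^k\le e^{bd}$. Thus
\begin{equation}\label{eq:arc}
|\chi(\zeta)|\le e^{\lambda k-\sigma\lambda d/2}\qquad(|\zeta-1|\le\sigma/4).
\end{equation}

The bound \eqref{eq:arc} holds on the arc $|\arg\zeta|\le\sigma/4$ of the unit circle, which has normalized length $\sigma/(4\pi)$. As $\log|\chi(0)|$ is at most the mean of $\log|\chi|$ over the circle, \eqref{eq:disc} and \eqref{eq:arc} give
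\[
|\chi(0)|\le2\exp\Bigl(\lambda k-\frac{\sigma^2\lambda d}{8\pi}\Bigr).
\]
The lemma follows because $8\pi<26$.
\end{proof}

\section{The lattice points inside the subspace}\label{sec:inside}

The term $v=0$ of $F_L(T-\lambda H)$ is $(1-\lambda+\lambda/R)^k$, which is roughly $e^{-\lambda k}$. We show that the full sum is not much larger. This is where we use that the vectors $e_i$, $i\in I$, are far from $W$.

\begin{lem}\label{lem:inside}
For $0\le\lambda\le\lambda_0$ we have $F_L(T-\lambda H)\le e^{-\lambda k+4\beta\lambda d}$.
\end{lem}

\begin{proof}
Let $P$ be the orthogonal projection onto $W^\perp$. Then $P_{ii}=\dist(e_i,W)^2\ge\sigma$ for $i\in I$.

\emph{Step 1: reduction to cosets of $L$.} Put $T_1(x)=T(x)e^{\lambda x^2/\beta}$. By \eqref{eq:pointwise} and the inequality $2|x|\le\beta+x^2/\beta$,
\[
0\le T-\lambda B\le e^{-\lambda+2\lambda|x|}\,T\le e^{-(1-\beta)\lambda}\,T_1.
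\]
Also $0\le S\le T_1*\varphi$ and $e^{\lambda}\le2$. Hence, with $\delta_0$ the unit mass at $0$,
\[
0\le T-\lambda H\le e^{-(1-\beta)\lambda}\;T_1*(\delta_0+2\lambda\varphi).
\]
Let $t$ run over the integer vectors supported on $I$, and put $\kappa(t)=\prod_{i\in I}(\delta_0+2\lambda\varphi)(t_i)$. Expanding the convolutions, we get
\begin{equation}\label{eq:step1}
F_L(T-\lambda H)\le e^{-\lambda k+\beta\lambda d}\sum_t\kappa(t)G(t),\qquad G(t):=\sum_{w\in L-t}\omega(w)\exp\Bigl(\frac\lambda\beta\sum_{i\in I}w_i^2\Bigr).
\end{equation}

\emph{Step 2: the bound for one coset.} We claim that
\begin{equation}\label{eq:step2}
G(t)\le\exp\bigl(\beta\lambda d-\tfrac18|Pt|^2\bigr).
\end{equation}
Put $\theta=\lambda/(\beta\sigma)$. By \eqref{eq:param} we have $\theta\le\frac18$ and $4\theta^2\le\beta\lambda$. Let
\[
M:=\theta\bigl(\diag(P_{11},\dots,P_{dd})-P\bigr),\qquad\Phi(w):=\exp\bigl(\langle Mw,w\rangle-\tfrac12\langle Pt,w\rangle\bigr).
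\]
The matrix $M$ has zero diagonal, so the exponent is affine in each variable, and $\Phi$ is convex in each variable. If $w\in L-t$ then $Pw=-Pt$. Hence $\langle Pw,w\rangle=|Pt|^2$ and $\langle Pt,w\rangle=-|Pt|^2$, and so
\[
\Phi(w)\ge\exp\Bigl(\frac\lambda\beta\sum_{i\in I}w_i^2+\bigl(\tfrac12-\theta\bigr)|Pt|^2\Bigr).
\]
The coset $L-t$ is separated. Lemma \ref{lem:convex} and the Cauchy--Schwarz inequality give
\[
e^{(1/2-\theta)|Pt|^2}G(t)\le\E\,\Phi(g)\le\bigl(\E\,e^{2\langle Mg,g\rangle}\bigr)^{1/2}\,e^{|Pt|^2/4}.
\]
The matrix $M/\theta$ is the difference of two symmetric matrices with spectrum in $[0,1]$. So the eigenvalues $a_1,\dots,a_d$ of $2M$ satisfy $|a_j|\le2\theta\le\frac14$, and their sum is zero. Since $-\frac12\log(1-2a)\le a+2a^2$ for $|a|\le\frac14$,
\[
\E\,e^{2\langle Mg,g\rangle}=\prod_j(1-2a_j)^{-1/2}\le e^{8\theta^2d}.
\]
Thus $G(t)\le\exp\bigl(4\theta^2d-(\frac14-\theta)|Pt|^2\bigr)$, which implies \eqref{eq:step2}.

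\emph{Step 3: the sum over the cosets.} Let $h=Pg/(4\pi)$. Then $e^{-|Pt|^2/8}=\E\,e^{2\pi i\langle t,h\rangle}$, and therefore
\begin{equation}\label{eq:step3}
\sum_t\kappa(t)e^{-|Pt|^2/8}=\E\prod_{i\in I}\bigl(1+2\lambda\widehat\varphi(h_i)\bigr)\le\E\,e^{2\lambda Z},\qquad Z:=\sum_{i\in I}\widehat\varphi(h_i).
\end{equation}
For $i\in I$ the Gaussian variable $h_i$ has standard deviation at least $\sqrt\sigma/(4\pi)$, so its density is at most $6/\sqrt\sigma$. The sum of a unimodal function over a coset of $\Z$ is at most its integral plus its maximum. Hence the density of $h_i$ modulo $1$ is at most $7/\sqrt\sigma$. By \eqref{eq:fejer} and the choice of $R$,
\[
\E Z\le\frac{7d}{R\sqrt\sigma}\le\frac{\beta d}2.
\]
Again by \eqref{eq:fejer}, $Z$ is a Lipschitz function of $g$ with constant $\ell=R\sqrt d/2$. The Gaussian concentration inequality \cite[Theorem 5.5]{BLM} states that such a function satisfies $\E\,e^{s(Z-\E Z)}\le e^{s^2\ell^2/2}$ for all real $s$. Using \eqref{eq:lamR}, we obtain
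\[
\E\,e^{2\lambda Z}\le\exp\bigl(\beta\lambda d+\tfrac12\lambda^2R^2d\bigr)\le e^{2\beta\lambda d}.
\]
Together with \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3}, this proves the lemma.
\end{proof}

\section{Proof of Proposition \ref*{prop:key}}\label{sec:key}

\subsection{Two random variables}
We first restate Lemmas \ref{lem:outside} and \ref{lem:inside} in terms of exponential moments.

\begin{lem}\label{lem:rv}
There are real random variables $X_\Lambda$ and $X_L$, each taking finitely many values, such that $\Prob(X_\Lambda=-k)\ge1/V$ and, for all $0\le z\le\lambda_0/2$,
\begin{align}
\bigl|\E\,e^{zX_\Lambda}-\E\,e^{zX_L}\bigr|&\le2e^{-\alpha zd/2},\label{eq:close}\\
\E\,e^{z|X_L|}&\le2e^{5\beta zd}.\label{eq:conc}
\end{align}
\end{lem}

\begin{proof}
Let $\Gamma\in\{\Lambda,L\}$. By Lemmas \ref{lem:pos} and \ref{lem:dom}, the polynomial
\[
s\mapsto F_\Gamma\bigl(T-R^{-2}H+sR^{-2}H\bigr)
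\]
has nonnegative coefficients, and its value at $s=1$ is $F_\Gamma(T)=1$. So it equals $\E\,s^{N_\Gamma}$ for a random variable $N_\Gamma$ with values in $\{0,\dots,k\}$. Put $X_\Gamma=R^2N_\Gamma-k$. As $\widehat T(0)=1$ and $\widehat H(0)=0$, Lemma \ref{lem:pos}(3) gives
\[
\Prob(X_\Lambda=-k)=F_\Lambda(T-R^{-2}H)\ge1/V.
\]

For $0\le z\le\lambda_0/2$, put $\lambda_+=R^{-2}(e^{R^2z}-1)$ and $\lambda_-=R^{-2}(1-e^{-R^2z})$. Then
\[
\E\,e^{zX_\Gamma}=e^{-zk}F_\Gamma(T+\lambda_+H),\qquad\E\,e^{-zX_\Gamma}=e^{zk}F_\Gamma(T-\lambda_-H).
\]
By \eqref{eq:lamR} we have $R^2z\le\beta/2$, and hence
\[
(1-\beta)z\le\lambda_-\le z\le\lambda_+\le(1+\beta)z\le\lambda_0.
\]
Lemma \ref{lem:outside} now bounds the left side of \eqref{eq:close} by $2e^{(\beta-\alpha)zd}$, which proves \eqref{eq:close}. Next, $F_L(T+\lambda_+H)\le F_L(T+\lambda_+B)\le e^{\lambda_+k}$ by Lemma \ref{lem:pos}, so that $\E\,e^{zX_L}\le e^{\beta zd}$. Finally, Lemma \ref{lem:inside} gives $\E\,e^{-zX_L}\le e^{5\beta zd}$. Adding the last two bounds, we get \eqref{eq:conc}.
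\end{proof}

\subsection{The size of the atom}
By \eqref{eq:conc}, the variable $X_L$ is very unlikely to be as small as $-k$. It remains to transfer this property to $X_\Lambda$, using only the moments in \eqref{eq:close}.

\begin{proof}[Proof of Proposition \ref{prop:key}]
Put $u=8/(\alpha d)$, and let $K$ be the largest even integer with $10Ku\le\lambda_0/2$. Then
\begin{equation}\label{eq:K}
K\ge\frac{\alpha\lambda_0d}{160}-2.
\end{equation}
We will show that
\begin{equation}\label{eq:goal}
V\ge3^K/8.
\end{equation}
This suffices: by \eqref{eq:param}, $\alpha\lambda_0/160=c_1\sigma^{10}$ for an absolute constant $c_1>0$, and then \eqref{eq:K} and \eqref{eq:goal} give $\log V\ge c_1\sigma^{10}d-\log72\ge c_1\sigma^{10}d-5$. Since $V\ge1$, we may assume that $K\ge2$.

Consider the polynomial
\[
p(y):=y^K\sum_{j=0}^{K-1}\binom{K-1+j}{j}(1-y)^j.
\]
For $0\le y\le1$, this is the probability that a coin with bias $y$ shows $K$ heads before it shows $K$ tails. Hence $p(y)+p(1-y)=1$ identically. The binomial coefficients in the sum add up to $\binom{2K-1}K\le4^K$. As $K$ is even, it follows that
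\begin{equation}\label{eq:p}
0\le1-p(y)\le\bigl(4\,|1-y|\max\{1,y\}\bigr)^K\qquad\text{for all }y\ge0.
\end{equation}
Moreover, $p$ involves only the monomials $y^l$ with $K\le l<2K$, and the absolute values of its coefficients add up to at most $8^K$.

Put $Y_\Gamma=e^{uX_\Gamma}$. Applying \eqref{eq:close} with $z=lu$ to each monomial, we get
\begin{equation}\label{eq:transfer}
\bigl|\E\,p(Y_\Lambda)-\E\,p(Y_L)\bigr|\le2\cdot8^Ke^{-4K}\le2\cdot3^{-K}.
\end{equation}
For $y=e^x$ with $x$ real, we have $4\,|1-y|\max\{1,y\}\le4|x|e^{2|x|}\le e^{10|x|}/(2e)$. So \eqref{eq:p}, and \eqref{eq:conc} with $z=10Ku$, give
\begin{equation}\label{eq:pL}
\E\bigl(1-p(Y_L)\bigr)\le2\,(2e)^{-K}e^{400\beta K/\alpha}=2\,(2\sqrt e)^{-K}\le2\cdot3^{-K}.
\end{equation}
On the event $X_\Lambda=-k$ we have $Y_\Lambda\le e^{-8}$, because $k\ge\sigma d\ge\alpha d$. On this event, therefore, $p(Y_\Lambda)\le(4e^{-8})^K\le\frac12$. Since $1-p(Y_\Lambda)$ is always nonnegative, \eqref{eq:transfer} and \eqref{eq:pL} yield
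\[
\frac1{2V}\le\E\bigl(1-p(Y_\Lambda)\bigr)\le4\cdot3^{-K}.
\]
This is \eqref{eq:goal}.
\end{proof}

\section{Proofs of Theorem \ref*{thm:main} and its corollaries}

\subsection{The triangular system}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c=c_1/(6\cdot2^{10})$, $\sigma=\eta^2/2$ and $r=\Delta(\Lambda)$. The lattice $\Lambda'=e^r\Lambda$ is separated and has covolume $V=e^{rd}$. By \eqref{eq:hyp},
\[
c_1\sigma^{10}d-5=6c\eta^{20}d-5\ge6rd+1>\log V.
\]
So condition \eqref{eq:long} fails for $\Lambda'$, whenever $W$ and $I$ satisfy the other hypotheses of Proposition \ref{prop:key}.

Put $N=\lfloor(1-2\sigma)d\rfloor+1$, so that $N\ge(1-\eta^2)d$. We choose independent vectors $w_1,\dots,w_N\in\Lambda'$ inductively. Suppose that $1\le j\le N$ and that $w_1,\dots,w_{j-1}$ have been chosen. Let $W_j$ be their span, and let
\[
J_j:=\{i:\dist(e_i,W_j)^2<\sigma\}.
\]
Taking the trace of the orthogonal projection onto $W_j$, we see that
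\[
(1-\sigma)\,\#J_j\le\sum_{i=1}^d\bigl(1-\dist(e_i,W_j)^2\bigr)=j-1.
\]
Hence
\begin{equation}\label{eq:J}
\#J_j\le j-1+\sigma d\le(1-\sigma)d.
\end{equation}
We may therefore take $W=W_j$, and take for $I$ the complement of $J_j$. The failure of \eqref{eq:long} provides a vector $w_j=(w_{1j},\dots,w_{dj})\in\Lambda'\smallsetminus W_j$ with
\begin{equation}\label{eq:wj}
|w_{ij}|<1\quad(i\in J_j),\qquad\sum_{i\notin J_j}w_{ij}^2<\sigma d.
\end{equation}

The subspaces $W_j$ increase with $j$, and so do the sets $J_j$. Permute the coordinates so that every $J_j$ is an initial segment of $\{1,\dots,d\}$. If we replace by zero all coordinates of $w_j$ outside $J_j\cap\{1,\dots,j\}$, we get a point of $\cQ_j$. By \eqref{eq:J}, at most $\sigma d$ indices of $J_j$ exceed $j$. So \eqref{eq:wj} gives
\[
\dist(w_j,\cQ_j)^2<\sigma d+\sigma d=\eta^2d.
\]
As $r\ge0$, the vectors $v_j=e^{-r}w_j\in\Lambda$ satisfy the same bound.
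\end{proof}

\subsection{Improvements to the theorems of Minkowski and Dirichlet}

\begin{proof}[Proof of Corollary \ref{cor:mink}]
If the conclusion fails, then \eqref{eq:hyp} holds. In the proof just given $J_1$ is empty, so \eqref{eq:wj} shows that $0<|v_1|<\eta\sqrt d$. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dir}]
For $\tau>0$, let $\Lambda_\tau\in X_d$ be the lattice of vectors
\[
(x,y)=\bigl(\tau^{1/m}(Aq-p),\ \tau^{-1/n}q\bigr),\qquad(p,q)\in\Z^m\times\Z^n.
\]
If $q$ is not one of the finitely many exceptions, then by the inequality of the arithmetic and geometric means,
\[
|x|^2+|y|^2\ge d\,\Bigl(\frac{|x|^2}m\Bigr)^{m/d}\Bigl(\frac{|y|^2}n\Bigr)^{n/d}\ge\eta^2d.
\]
If $q$ is exceptional and $(p,q)\ne0$, then $|Aq-p|$ is bounded away from zero. Indeed, a relation $Aq=p$ with $q\ne0$ would make every multiple of $q$ exceptional. So $\Lambda_\tau$ satisfies the hypothesis of Corollary \ref{cor:mink} for all large $\tau$. Writing $\gamma=\exp(1-c\eta^{20}d)$, we obtain $(p,q)\ne0$ with
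\[
\|Aq-p\|^m<\gamma^{m/d}/\tau,\qquad\|q\|^n<\gamma^{n/d}\tau.
\]
For large $\tau$ the first inequality forces $q\ne0$. It remains to put $t=\gamma^{n/d}\tau$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:field}]
The vectors $(\iota_i(x)/b_i)_{1\le i\le d}$, $x\in\mathfrak a$, form a lattice of covolume
\[
V=\rho^{d/2}\operatorname{N}(\mathfrak a)/(b_1\cdots b_d).
\]
Let $\Lambda\in X_d$ be its dilate by $V^{-1/d}$. A nonzero $x\in\mathfrak a$ has norm at least $\operatorname{N}(\mathfrak a)$ in absolute value. So for every nonzero $v\in\Lambda$, the product of the coordinates has absolute value at least $\rho^{-d/2}$, and therefore $|v|^2\ge d/\rho$. Corollary \ref{cor:mink}, with $\eta=\rho^{-1/2}<1$, gives a nonzero $v\in\Lambda$ with $\|V^{1/d}v\|^d<V\exp(1-c\rho^{-10}d)\le1$.
\end{proof}

\subsection{The measure estimate}
We use the mean value formula of Siegel and Rogers \cite{S2,R}. It states that for $1\le l\le d-1$ and Borel sets $E_1,\dots,E_l\subset\R^d$, the $\mu_d$-average of the number of linearly independent tuples $(v_1,\dots,v_l)$ with $v_j\in\Lambda\cap E_j$ equals $\prod_j\vol(E_j)$.

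\begin{proof}[Proof of Corollary \ref{cor:measure}]
Define $\eta>0$ by $c\eta^{20}=r+1/d$. We may assume that $\eta^2\le\frac12$, since otherwise the bound is trivial for a suitable $C$. Let $l=\lceil d/2\rceil\le d-1$ and $E_j=\{x:\dist(x,\cQ_j)<\eta\sqrt d\}$. The set $E_j$ lies in the product of a ball of radius $2\sqrt d$ in $\R^j$ and a ball of radius $\eta\sqrt d$ in $\R^{d-j}$. Comparison with the Gaussian integral shows that a ball of radius $a\sqrt d$ in $\R^i$ has volume at most $a^ie^{\pi d}$. Hence $\vol(E_j)\le(2e^{2\pi})^d\eta^{d-j}$.

By Theorem \ref{thm:main}, every lattice in $\Delta^{-1}[0,r]$ contains, after one of the $d!$ permutations of the coordinates, an independent tuple in $E_1\times\dots\times E_l$. Since $\sum_{j\le l}(d-j)\ge d^2/4$, we conclude that
\[
\mu_d\bigl(\Delta^{-1}[0,r]\bigr)\le d!\,(2e^{2\pi})^{d^2}\eta^{d^2/4}\le\bigl(C(r+1/d)\bigr)^{d^2/80}.\qedhere
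\]
\end{proof}

\end{document}
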